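\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dga}{\dot\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathfrak h}
\newcommand{\JJ}{\mathcal J}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Rigidity of Busemann convex G-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Busemann G-space of nonpositive curvature is affinely
equivalent to a locally CAT(0) space, and that all its tangent spaces are
isometric. For complete reversible metrics, this removes all smoothness
assumptions from the rigidity theorem of Ivanov and Lytchak.
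It follows that such a space is a continuous Finsler manifold. Either it is
itself locally CAT(0), or every geodesic of its universal cover lies in a
normed plane.
\end{abstract}

\maketitle

\section{Introduction}

Busemann formulated his notion of nonpositive curvature \cite{Bu48} for
G-spaces. These metric spaces retain the qualitative behavior of geodesics in
Finsler manifolds but come with no differentiable structure.
Throughout the paper a \emph{geodesic} is a locally shortest path of constant
speed, possibly zero.

\begin{defn}
A geodesic metric space $(X,d)$ is \emph{Busemann convex} if
$t\mapsto d(\gamma_1(t),\gamma_2(t))$ is convex for any two geodesics, and
\emph{Busemann NPC} if this holds near each point.
A complete, locally compact, Busemann NPC space is a \emph{G-space} if each
nonconstant geodesic has exactly one extension to a geodesic defined on~$\R$.
Two metrics are \emph{affinely equivalent} if they have the same parametrized
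geodesics.
\end{defn}

This agrees with Busemann's axioms, see \cite[Remark 2.6]{FG2}.

Ivanov and Lytchak \cite{IL} proved that a smooth, strongly convex Finsler
metric is Busemann NPC only if it is affinely equivalent to a Riemannian metric
of nonpositive curvature. The converse rests on \cite{KVK}.
Their proof differentiates the geodesic spray. They propose extending the result
to non-smooth metrics, and they ask whether a Busemann convex space has a CAT(0)
space naturally associated with it \cite[Question~1]{IL}.
We answer this for all G-spaces.

\begin{theorem}\label{thm:main}
Let $(X,d)$ be a Busemann NPC G-space of dimension $n$. Then $d$ is affinely
equivalent to a locally CAT(0) length metric $\rho$.
One can choose $\rho$ so that $d\le\rho\le\sqrt n\,d$ and every isometry of $d$
preserves~$\rho$.
\end{theorem}

Nothing is assumed about the regularity of $d$, and there is no lower curvature
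bound. Uniqueness of extensions cannot be dropped: \cite[Section~6]{IL} gives a
geodesically complete Busemann convex topological plane that is not affinely
equivalent to any CAT(0) space.

By a theorem of Andreev \cite{An14,An17}, $X$ has finite dimension and its tangent
cones $T_x$ are strictly convex normed spaces. Their norms need not be
differentiable. The next result is a metric form of the Berwald property.

\begin{theorem}\label{thm:berwald}
For every geodesic $\gamma:[0,1]\to X$ in a Busemann NPC G-space there is a linear
isometry $T_{\gamma(0)}\to T_{\gamma(1)}$ sending $\dga(0)$ to $\dga(1)$.
In particular, all tangent cones are isometric to one normed space~$V$.
\end{theorem}

Theorem \ref{thm:main} shows that the fundamental group of a compact Busemann NPC
G-space is a CAT(0) group. It also yields a differentiable structure.

\begin{cor}\label{cor:finsler}
A Busemann NPC G-space is a $C^1$ manifold whose distance is induced by a
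continuous Finsler structure.
\end{cor}

For locally CAT spaces this is due to Berestovskii \cite{Be}.
Fujioka and Gu \cite[Theorem~1.2]{FG1} obtained a Finsler structure under a weaker
convexity condition, but assuming that distance functions are differentiable
along geodesics.

The proof also shows that a non-Euclidean tangent norm forces higher rank.

\begin{cor}\label{cor:rank}
Let $X$ and $V$ be as in Theorem \ref{thm:berwald}.
\begin{enumerate}
\item If $V$ has finitely many linear isometries, then $X$ is locally isometric to $V$.
\item If $V$ is not Euclidean, then every geodesic in the universal cover of $X$
lies in an isometrically embedded normed plane.
\item If the universal cover of $X$ is Gromov hyperbolic, then $(X,d)$ is locally CAT(0).
\end{enumerate}
\end{cor}

Previously, Fujioka and Tashiro \cite{FT} proved flatness under the measure
contraction property MCP$(0,N)$. The general structure theory of geodesically
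complete Busemann spaces is developed in \cite{FG2}.
To our knowledge, Theorems \ref{thm:main} and \ref{thm:berwald} are new even for surfaces.
In Section \ref{sec:low} we classify the spaces of dimension at most three.

\subsection*{Outline of the proof}
Two ideas are taken from \cite{IL}: to study Jacobi fields near their zeros, and
to obtain the Riemannian metric from an inner product canonically attached to the
norm. Here Jacobi fields exist only along almost every geodesic and satisfy no
differential equation. In its place we use an inequality whose error terms are
second differences of convex functions, and therefore telescope.
This gives Theorem \ref{thm:berwald} (Section \ref{sec:transport}), and a first
variation formula along geodesics whose Jacobi fields have full rank
(Section \ref{sec:variation}).

The main difficulty is that $\exp_x$ is not known to be absolutely continuous, so
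the remaining geodesics might form a set of positive measure.
In Section \ref{sec:flats} we use the coarea formula to show that $\exp_x$ is
isometric on certain straight lines. Only degeneracies of corank one matter for
this, and they can be analyzed directly.
These lines are analogous to the normal spaces of holonomy orbits in Olmos's proof
of Berger's theorem \cite{Ol}. They give the first variation formula almost
everywhere. The CAT(0) inequality then follows from the symmetry of mixed partial
derivatives (Section \ref{sec:proof}).

\subsection*{What remains open}
Our distances are symmetric and complete, whereas \cite{IL} also covers smooth
metrics that are non-reversible or incomplete.
We do not prove the converse of Theorem \ref{thm:main}, namely that a G-space
affinely equivalent to a locally CAT(0) space is Busemann NPC. This is a case of
\cite[Question~2]{IL}. Nor do we treat continuous Finsler metrics with branching
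geodesics.

\section{Preliminaries}\label{sec:prel}

Until further notice $X$ is a simply connected Busemann NPC G-space.
By the Cartan--Hadamard theorem \cite{AB}, it is Busemann convex.
Hence all geodesics are shortest paths, and any $x,y\in X$ determine a unique
geodesic $\gamma_{xy}:\R\to X$ with $\gamma_{xy}(0)=x$ and $\gamma_{xy}(1)=y$.
Since $X$ is proper, uniqueness implies that $\gamma_{xy}$ depends continuously on $(x,y)$.

\subsection{Tangent spaces}
Let $T_x$ be the set of geodesics $\gamma:\R\to X$ with $\gamma(0)=x$, with the distance
$\lim_{t\downarrow0}d(\gamma_1(t),\gamma_2(t))/t$.

\begin{thm}[Andreev \cite{An14,An17}]
The space $T_x$ is isometric to a finite-dimensional normed space with strictly convex norm.
\end{thm}

We take the constant geodesic as the origin. Scalar multiplication is then linear
reparametrization. Write $\dga(t)\in T_{\gamma(t)}$ for $\gamma(t+\cdot)$, and put
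$\log_xy=\dga_{xy}(0)$. By convexity, $\log_x:X\to T_x$ is a $1$-Lipschitz proper
bijection, hence a homeomorphism. Its inverse is $\exp_x$.
Thus $\dim T_x=n$ for all $x$. The case $n\le1$ is trivial, so we assume $n\ge2$.

A \emph{norming functional} of $w\ne0$ is a covector $\xi$ with $\|\xi\|=1$ and $\xi(w)=\|w\|$.
The next two lemmas are versions of familiar facts about tangent cones and distance
coordinates, cf.\ \cite{LN,FG1,FG2}. We prove them in the form we need.

\begin{lem}\label{lem:cont}
For each $x$ there are linear isomorphisms $A_y:T_y\to T_x$, with $A_x=\mathrm{id}$, such that
$\|A_y^{\pm1}\|\to1$ and $A_y\circ\log_y\to\log_x$ locally uniformly as $y\to x$.
\end{lem}

\begin{proof}
It suffices to find such maps along a subsequence of any sequence $y_k\to x$.
By compactness we may assume that there are a normed space $E$ and isomorphisms
$B_k:T_{y_k}\to E$ with $\|B_k^{\pm1}\|\to1$, and that $B_k\log_{y_k}$ converges
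locally uniformly to a $1$-Lipschitz map $\ell$. Put $f=\ell\circ\exp_x$.
Continuity of geodesics gives $f(ta)=tf(a)$ for $t\in\R$, and $\|f(a)\|=\|a\|$. Moreover,
$$
\|f(a)-f(b)\|\le \lim_{t\downarrow0}t^{-1}d(\exp_xta,\exp_xtb)=\|a-b\| .
$$
Let $a$ be a unit vector at which the norm has a differential $\xi$, and let $\xi'$
be a norming functional of $f(a)$. Then
$$
t-\|ta-b\|\le\xi'(f(b))\le\|ta+b\|-t .
$$
Letting $t\to\infty$ gives $\xi'\circ f=\xi$. The norm of $T_x$ is the supremum of
these functionals $\xi$, so $f$ preserves distances.
It is onto by invariance of domain, and linear by the Mazur--Ulam theorem.
Take $A_{y_k}=f^{-1}B_k$.
\end{proof}

In particular, geodesics $\gamma_k$ converge to a geodesic $\gamma$ with $\gamma(0)=x$
if and only if $\gamma_k(0)\to x$ and $A_{\gamma_k(0)}\dga_k(0)\to\dga(0)$.

\begin{lem}\label{lem:chart}
For each $x$ there is a bi-Lipschitz chart $\varphi_x$ near $x$, with values in $T_x$,
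such that $\varphi_x(x)=0$ and
\begin{equation}\label{eq:chart}
\varphi_x(z)-\varphi_x(y)=A_y\log_yz+o(d(y,z)),\qquad y,z\to x .
\end{equation}
\end{lem}

\begin{proof}
Take $a$ and $\xi$ as in the last proof. Put $q=\exp_x(-a)$ and $f=d(q,\cdot)$.
If $\xi_y$ is a norming functional of $-\log_yq$, then
$$
f(z)\ge\|\log_yz-\log_yq\|\ge f(y)+\xi_y(\log_yz),
$$
and $\xi_yA_y^{-1}\to\xi$ as $y\to x$.
Convergence of unit speed geodesics through $y$ and $z$ shows that
$A_z\log_zy=-A_y\log_yz+o(d(y,z))$. Exchanging $y$ and $z$, we therefore get
$$
f(z)-f(y)=\xi(A_y\log_yz)+o(d(y,z)).
$$
Choose $n$ such functions $f_i$ whose functionals $\xi_i$ form a basis, and define
$\varphi_x$ by $\xi_i\circ\varphi_x=f_i-f_i(x)$. Then \eqref{eq:chart} holds.
So $\varphi_x$ is bi-Lipschitz near $x$, and it is open by invariance of domain.
\end{proof}

\subsection{Differentials}
Fix a sequence of scales $\eps\to0$ and a nonprincipal ultrafilter on it.
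All limits in $\eps$ are taken along this ultrafilter.
Points $y_\eps$ \emph{represent} $a\in T_x$ if $\lim\eps^{-1}\log_xy_\eps=a$.
If $z_\eps$ represent $b$, then \eqref{eq:chart} gives
\begin{equation}\label{eq:rep}
\lim\eps^{-1}A_{y_\eps}\log_{y_\eps}z_\eps=b-a,\qquad \lim\eps^{-1}d(y_\eps,z_\eps)=\|b-a\| .
\end{equation}
We use the same language for strictly convex normed spaces and for $\ell^2$-products.
For a Lipschitz map $f$ between such spaces, let $D_xf(a)$ be the vector represented
by $f(y_\eps)$. The map $D_xf$ exists at every point, has the same Lipschitz bound as $f$,
and obeys the chain rule.

Kirchheim's theorem \cite{Ki} says the following. For a Lipschitz map $f$ from a domain in $\R^m$
to a metric space, and for almost every $x$, there is a seminorm $N$ with
$$
d(f(x+a),f(x+b))=N(a-b)+o(|a|+|b|).
$$
In our setting this gives $\|D_xf(a)-D_xf(b)\|=N(a-b)$, and strict convexity of the
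target forces $D_xf$ to be linear.
Applying this in charts, we see that all our Lipschitz maps have linear differentials
almost everywhere. These agree almost everywhere with the classical differentials in charts.
The area and coarea formulas \cite[3.2.3, 3.2.11]{Fe} are always applied in charts or in normed spaces.

We normalize Lebesgue measure on each $T_x$ so that the unit ball has volume one,
and write $\Jac$ for the corresponding absolute determinant.
A \emph{contraction} is a linear map of norm at most one. It has $\Jac\le1$, with equality only if it is an isometry.

\subsection{Jacobi fields}
Identify the space $\mathcal G$ of geodesics with $X\times X$ by
$\gamma\mapsto(\gamma(-1),\gamma(2))$.
For $t\in[-1,2]$ the map $e_t(\gamma)=\gamma(t)$ is $1$-Lipschitz.
A \emph{Jacobi field} along $\gamma$ is an element $J$ of $\JJ=T_\gamma\mathcal G$.
We denote its norm by $|J|$, put $J(t)=D_\gamma e_t(J)$, and choose geodesics $\gamma^J_\eps$ representing $J$.
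By \eqref{eq:rep}, the function $t\mapsto\|J_1(t)-J_2(t)\|$ is convex and bounded by $|J_1-J_2|$.

Call $\gamma$ \emph{regular} if $J\mapsto J(t)$ is linear for all $t\in(-1,2)$
and $J\mapsto(J(0),J(1))$ is an isomorphism.
For almost every $\gamma$, linearity holds at all rational $t$. It then holds at all $t$,
because by continuity $\|J_1(t)-J_2(t)\|$ is still a seminorm of $J_1-J_2$.
The Lipschitz homeomorphism $(e_0,e_1):\mathcal G\to X\times X$ sends null sets to null sets,
and does the same to its set of critical points.
Hence \emph{$\gamma_{xy}$ is regular for almost every $(x,y)$}.

A regular geodesic has \emph{full rank at $t$} if $J\mapsto J(t)$ is onto $T_{\gamma(t)}$.
This is an open condition on $t$, and it holds at $0$ and $1$.
Let $K_0$ and $K_1$ be the $n$-dimensional spaces of fields vanishing at $0$ and at $1$.

Let $\gamma=\gamma_{xy}$ be regular, let $L=D_y\log_x$, and let $J\in K_0$.
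Consider the geodesics $\sigma_\eps$ from $x$ to $\gamma_\eps^J(1)$.
By convexity, $\sigma_\eps(t)$ represent $J(t)$ for $t\in[0,1]$.
Since $\log_x\sigma_\eps(t)=t\log_x\sigma_\eps(1)$, we get
\begin{equation}\label{eq:L}
t\,\|L(J(1))\|\le\|J(t)\|,\qquad J\in K_0,\quad 0\le t\le1 .
\end{equation}
So $\gamma$ has full rank on $[0,1]$ whenever $L$ is linear and invertible.

\begin{lem}\label{lem:dense}
The pairs $(x,y)$ for which $\gamma_{xy}$ is regular and has full rank on $[0,1]$ are dense in $X\times X$.
\end{lem}

\begin{proof}
For almost every $x$, almost every $y$ has $\gamma_{xy}$ regular and $L$ linear.
The Lipschitz map $\log_x$ sends the remaining points, and those with $L$ singular,
to a null set. The complement of this null set is dense in $T_x$, and $\exp_x$ is a homeomorphism.
\end{proof}

\subsection{Isometries of a normed space}\label{sub:H}
Let $V$ be a strictly convex normed space of dimension $n$. Let $H$ be its compact group of
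linear isometries, with Lie algebra $\hh$.
The John ellipsoid of the unit ball defines an inner product $\langle\cdot,\cdot\rangle$
with norm $|\cdot|$. It is preserved by linear isometries and satisfies
$\|v\|\le|v|\le\sqrt n\|v\|$.

Let $\pi:V\to\R^m$ be given by generators of the algebra of $H$-invariant polynomials.
Its fibers are the orbits of $H$. Call $v$ \emph{generic} if $d\pi_v$ has maximal rank.
For such $v$ the constant rank theorem gives $\ker d\pi_v=\hh v$.
The non-generic vectors form a proper $H$-invariant algebraic set.
Passing repeatedly to singular loci \cite{Wh}, we write this set as a finite union of
$H$-invariant submanifolds of positive codimension.

A vector $w$ is \emph{horizontal at $v$} if it minimizes the norm in $w+\hh v$.
Each coset of $\hh v$ contains exactly one such vector.
By the Hahn--Banach theorem, $w\ne0$ is horizontal at $v$ if and only if one of its
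norming functionals vanishes on $\hh v$.
Note that every norming functional of $w$ vanishes on $\hh w$.

\begin{lem}\label{lem:H}
For each $v\in V$ there is $C$ such that every contraction $A$ of $V$ with $Av=v$ satisfies
$\|d\pi_v\circ A-d\pi_v\|\le C(1-\Jac A)$.
\end{lem}

\begin{proof}
We have $d\pi_{gv}\circ g=d\pi_v$ for $g\in H$. So it suffices to show that every
contraction $A$ lies within $C(1-\Jac A)$ of $H$.
Suppose instead that $1-\Jac A_k=o(r_k)$, where $r_k>0$ is the Hilbert--Schmidt distance
from $A_k$ to $H$. Then $r_k\to0$.
After multiplying by elements of $H$ and passing to a subsequence, we have
$A_k=1+r_kS_k$, where $S_k\perp\hh$ and $S_k\to S\ne0$.
The trace of $S$ is zero. For $t\ge0$, the map $e^{tS}=\lim A_k^{\lfloor t/r_k\rfloor}$
is a contraction of determinant one, so it lies in $H$. Thus $S\in\hh$, a contradiction.
\end{proof}

\section{Transport along geodesics}\label{sec:transport}

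The following consequence of convexity replaces the Jacobi equation.

\begin{lem}\label{lem:defect}
Let $\gamma_1,\gamma_2$ be geodesics and $f(\tau)=d(\gamma_1(\tau),\gamma_2(\tau))$.
For $x=\gamma_1(s)$ and $t=s+h$ with $h\ne0$,
$$
\|\log_x\gamma_2(t)-\log_x\gamma_1(t)\|\ge f(t)-\big(f(s+h)-2f(s)+f(s-h)\big).
$$
\end{lem}

\begin{proof}
Let $\sigma$ be the geodesic with $\sigma(s)=x$ and $\sigma(t)=\gamma_2(t)$.
For $\tau=s+\lambda h$ with $0<\lambda<1$, convexity gives
$$
d(\sigma(\tau),\gamma_2(\tau))\le(1-\lambda)f(s),\qquad
f(\tau)\ge f(s)+\lambda(f(s)-f(s-h)).
$$
Hence $d(\gamma_1(\tau),\sigma(\tau))\ge\lambda(2f(s)-f(s-h))$.
Divide by $\lambda$ and let $\lambda\to0$.
\end{proof}

Fix a regular geodesic $\gamma$, an interval $[a,b]\subset[0,1]$, and a subspace $W\subset\JJ$
such that the evaluation $W\to T_{\gamma(t)}$ is an isomorphism for all $t\in[a,b]$.
Such data exist around every time at which $\gamma$ has full rank.
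Constants $C$ depend only on these data.
For small $h\ne0$ and $s\in[a,b]$ put
$$
\delta_s(Y)=\|Y(s+h)\|-2\|Y(s)\|+\|Y(s-h)\|,\qquad
\eta_s=\int_{Y\in W,\ |Y|\le1}\delta_s(Y)\,dY .
$$
The convex function $\|Y(\cdot)\|$ is $C|Y|$-Lipschitz on $[-\frac12,\frac32]$.
Thus $0\le\delta_s(Y)\le C|h||Y|$. For points $t_0,\dots,t_N\in[a,b]$ with constant
step $h$, the second differences telescope, and we get
\begin{equation}\label{eq:sum}
\sum_i\eta_{t_i}\le C|h| .
\end{equation}

Let $s$ and $t=s+h$ lie in $[a,b]$. Let $J\in\JJ$ and $x_\eps=\gamma^J_\eps(s)$.
Define $\beta=\beta^J_{s,t}:T_{\gamma(t)}\to T_{\gamma(s)}$ by
$$
\beta(w)=\lim\eps^{-1}A_{x_\eps}\big(\log_{x_\eps}y_\eps-\log_{x_\eps}\gamma^J_\eps(t)\big),
$$
where $y_\eps$ represent $J(t)+w$. This map is $1$-Lipschitz and $\beta(0)=0$. It need not be linear.

\begin{lem}\label{lem:beta}
If $|h|$ is small enough, independently of $J$ and $s$, then at almost every point $D\beta$ is a
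contraction sending $\dga(t)$ to $\dga(s)$, and
\begin{equation}\label{eq:jac}
\int_{\|w\|\le R}(1-\Jac D_w\beta)\,dw\le CR^n\eta_s\qquad\text{for all }R>0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\sigma_\eps$ be the geodesic with $\sigma_\eps(s)=x_\eps$ and $\sigma_\eps(t)=y_\eps$.
Then $\sigma_\eps\to\gamma$. By \eqref{eq:rep}, the points $\sigma_\eps(t+\lambda\eps)$
represent $J(t)+w+\lambda\dga(t)$. Hence
$\beta(w+\lambda\dga(t))=\beta(w)+\lambda\dga(s)$, which proves the first claim.

For $w\in T_{\gamma(t)}$ let $Y_w\in W$ be the field with $Y_w(t)=w$.
Lemma \ref{lem:defect}, applied to $\gamma_\eps^J$ and $\gamma_\eps^{J+Y_w}$, gives
\begin{equation}\label{eq:lower}
\|\beta(w)\|\ge\|w\|-\delta_s(Y_w)\ge\tfrac12\|w\|
\end{equation}
for small $|h|$.

Next, $\beta$ is onto. Given $z\ne0$ in $T_{\gamma(s)}$, consider the continuous path
$$
c_\eps(\tau)=\exp_{x_\eps}\big(\log_{x_\eps}\gamma^J_\eps(t)+\tau\eps A_{x_\eps}^{-1}z\big),\qquad 0\le\tau\le1 .
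$$
Let $\tau_\eps$ be the first time at which it is at distance $3\eps\|z\|$ from $c_\eps(0)$,
and let $\tau_\eps=1$ if there is no such time.
The points $c_\eps(\tau_\eps)$ represent some $J(t)+w$ with $\beta(w)=(\lim\tau_\eps)z$.
By \eqref{eq:lower}, $\|w\|\le2\|z\|$. So $\tau_\eps=1$ along the ultrafilter, and $\beta(w)=z$.

The integral of $e^{-\|\cdot\|/R}$ is the same in all $n$-dimensional normed spaces.
Hence surjectivity and the area formula give
$$
\int e^{-\|\beta(w)\|/R}\Jac D_w\beta\,dw\ge\int e^{-\|w\|/R}\,dw .
$$
Combining this with \eqref{eq:lower} and the homogeneity of $\delta_s$, we obtain
\begin{align*}
\int e^{-\|\beta(w)\|/R}(1-\Jac D_w\beta)\,dw
&\le\int\big(e^{-\|\beta(w)\|/R}-e^{-\|w\|/R}\big)\,dw\\
&\le\int R^{-1}\delta_s(Y_w)\,e^{-\|w\|/2R}\,dw\le CR^n\eta_s .
\end{align*}
The weight on the left is at least $e^{-1}$ for $\|w\|\le R$. This proves \eqref{eq:jac}.
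\end{proof}

\begin{prop}\label{prop:transport}
For every geodesic $\gamma$ and all $s,t$, there is a linear isometry
$T_{\gamma(s)}\to T_{\gamma(t)}$ sending $\dga(s)$ to $\dga(t)$.
\end{prop}

\begin{proof}
First let $\gamma$, $[a,b]$ and $W$ be as above, and divide $[a,b]$ into steps of length $h$.
By Lemma \ref{lem:beta}, there are contractions $T_{\gamma(t_{i+1})}\to T_{\gamma(t_i)}$
which respect the velocity of $\gamma$ and have $\Jac\ge1-C\eta_{t_i}$.
By \eqref{eq:sum}, their composition has $\Jac\ge1-Ch$.
A subsequential limit as $h\to0$ is an isometry $T_{\gamma(b)}\to T_{\gamma(a)}$
respecting the velocity.

This proves the claim for $s=0$ and $t=1$ when $\gamma$ is regular and has full rank on $[0,1]$.
These geodesics are dense by Lemma \ref{lem:dense}, and the claim passes to limits by
Lemma \ref{lem:cont}. Other values of $s,t$ follow by reparametrization.
\end{proof}

From now on $V$ denotes the common model of the spaces $T_x$.
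The inner product, the map $\pi$, and the notions of generic and horizontal vectors
make sense in every $T_x$.
By compactness, an almost isometry of $V$ is close to $H$.
So we may and do take the maps $A_y$ in Lemmas \ref{lem:cont} and \ref{lem:chart} to be isometries.

\section{First variation in full rank}\label{sec:variation}

By Proposition \ref{prop:transport}, $\Delta(\gamma)=\pi(\dga(t))$ does not depend on $t$.
For $t=s+h$ with $h\ne0$ we have
\begin{equation}\label{eq:Delta}
\Delta(\gamma)=\pi\big(h^{-1}\log_{\gamma(s)}\gamma(t)\big)=\pi\big(-h^{-1}\log_{\gamma(t)}\gamma(s)\big).
\end{equation}
Thus $\Delta$ is a locally Lipschitz function of the pair $(\gamma(s),\gamma(t))$.
We add to the definition of a regular geodesic the requirement that
$\phi=D_\gamma\Delta$ be linear on $\JJ$.
It remains true that $\gamma_{xy}$ is regular for almost every $(x,y)$.
For $J\in\JJ$ write $\bar J(t)=d\pi_{\dga(t)}(J(t))$.

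\begin{prop}\label{prop:gauss}
If a regular geodesic has full rank on an interval $I\subset[0,1]$, then
$$
\bar J(t)-\bar J(s)=(t-s)\,\phi(J)\qquad\text{for all } s,t\in I,\ J\in\JJ .
$$
\end{prop}

\begin{proof}
The claim is local in time and linear in $J$.
At a time of full rank, the subspaces on which evaluation is an isomorphism span $\JJ$.
So it suffices to treat the fields in $W$, with $[a,b]$ and $W$ as in Section \ref{sec:transport}.

Let $t=s+h$ with $|h|$ small, and put
$$
\chi^J_{s,t}(w)=d\pi_{\dga(s)}\big(\beta^J_{s,t}(w)\big)-d\pi_{\dga(t)}(w).
$$
Identify both tangent spaces with $V$ so that both velocities become the same fixed vector.
Lemma \ref{lem:H} then gives $\|D\chi^J_{s,t}\|\le C(1-\Jac D\beta^J_{s,t})$ almost everywhere.
Since $\chi^J_{s,t}(0)=0$, integration along rays and \eqref{eq:jac} yield
\begin{equation}\label{eq:chi}
\int_{\|w\|\le R}|\chi^J_{s,t}|
\le R\int_0^1\lambda^{-n}\int_{\|w\|\le\lambda R}\|D\chi^J_{s,t}\|\,dw\,d\lambda
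\le CR^{n+1}\eta_s .
\end{equation}

Take $J_1,J_2\in W$ and put $Y=J_2-J_1$.
Let $\sigma_\eps$ be the geodesic through $\gamma_\eps^{J_1}(s)$ at time $s$ and
$\gamma_\eps^{J_2}(t)$ at time $t$.
The limit $\Phi=\lim\eps^{-1}(\Delta(\sigma_\eps)-\Delta(\gamma))$ is a Lipschitz function of $(J_1,J_2)$.
Compare $\sigma_\eps$ with $\gamma_\eps^{J_1}$ by the first formula in \eqref{eq:Delta},
and with $\gamma_\eps^{J_2}$ by the second. This gives
\begin{align*}
h\big(\Phi-\phi(J_1)\big)&=\bar Y(t)+\chi^{J_1}_{s,t}(Y(t)),\\
h\big(\phi(J_2)-\Phi\big)&=-\bar Y(s)+\chi^{J_2}_{t,s}(-Y(s)).
\end{align*}
In particular, both error terms are continuous in $(J_1,J_2)$. Adding the two identities, we get
$$
|h\phi(Y)-\bar Y(t)+\bar Y(s)|\le|\chi^{J_1}_{s,t}(Y(t))|+|\chi^{J_2}_{t,s}(-Y(s))| .
$$
Integrate over $J_1,J_2$ in the unit ball of $W$. On the right, apply \eqref{eq:chi} to the first
term with $J_1$ fixed, and to the second with $J_2$ fixed.
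The left side is the length of a vector depending linearly on $Y$. Therefore
$$
|h\phi(Y)-\bar Y(t)+\bar Y(s)|\le C(\eta_s+\eta_t)|Y|\qquad\text{for all }Y\in W .
$$
Sum this along a subdivision of any subinterval of $[a,b]$, use \eqref{eq:sum}, and let $h\to0$.
\end{proof}

\section{Horizontal lines}\label{sec:flats}

We now go beyond geodesics of full rank. The first step concerns corank at most one.

\begin{lem}\label{lem:corank}
Suppose that $\gamma=\gamma_{xy}$ is regular, $v=\log_xy$ is generic, and
$L=D_y\log_x$ is linear of rank at least $n-1$.
Then every $w\in T_x$ horizontal at $v$ belongs to $\im L$.
If $L$ has rank $n$, then $LPw=w$ for each linear isometry $P:T_x\to T_y$ with $Pv=\dga(1)$.
\end{lem}

\begin{proof}
Write $\bar z=d\pi_v(z)$ for $z\in T_x$.
Since $v$ is generic, $w$ is the only vector $z$ with $\bar z=\bar w$ and $\|z\|\le\|w\|$.
By \eqref{eq:Delta},
\begin{equation}\label{eq:phiL}
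\phi(J)=\overline{L(J(1))}\qquad\text{for }J\in K_0 .
\end{equation}

Suppose first that $\gamma$ has full rank on $[0,1]$. By \eqref{eq:L}, this includes the case where $L$ has rank $n$.
Take $J\in K_0$ with $J(1)=Pw$. Proposition \ref{prop:gauss} and \eqref{eq:phiL} give
$\overline{LPw}=\bar J(1)=\bar w$. As $\|LPw\|\le\|w\|$, we conclude that $LPw=w$.

Otherwise, let $t_1$ be the first time in $[0,1]$ at which some nonzero $k\in K_1$ vanishes.
Then $\gamma$ has full rank on $[0,t_1)$, and $0<t_1<1$.
By convexity $k$ vanishes on $[t_1,1]$.
Since $\Delta$ is a Lipschitz function of the positions at times $t_1$ and $1$, we have $\phi(k)=0$.
By Proposition \ref{prop:gauss}, $\bar k$ is constant on $[0,t_1)$. It tends to zero at $t_1$. Thus
$$
k(t)\ne0\quad\text{and}\quad\bar k(t)=0\qquad\text{for }0\le t<t_1 .
$$

Choose a subspace $U\subset K_0$ of dimension $n-1$ on which $J\mapsto L(J(1))$ is injective.
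By \eqref{eq:L}, $J\mapsto\|J(t_1)\|$ is a norm on $U$.
For $J\in U$, $\lambda\in\R$ and $t<t_1$, convexity of $\|J+\lambda k\|$ on $[t,1]$ gives
$$
\|J(t_1)\|\le\frac{1-t_1}{1-t}\|J(t)+\lambda k(t)\|+\frac{t_1-t}{1-t}\|J(1)\| .
$$
The last term can be absorbed on the left. So, uniformly in $J$ and $\lambda$,
\begin{equation}\label{eq:orth}
\|J(t_1)\|\le(1+o(1))\,\|J(t)+\lambda k(t)\|,\qquad t\uparrow t_1 .
\end{equation}
For $t$ close to $t_1$, the map $(J,\lambda)\mapsto J(t)+\lambda k(t)$ is therefore injective,
and hence onto $T_{\gamma(t)}$.

Let $P_t:T_x\to T_{\gamma(t)}$ be a linear isometry with $P_tv=\dga(t)$, and solve
$J(t)+\lambda k(t)=P_tw$. Then $\bar J(t)=\bar w$. Put $z_t=tL(J(1))\in\im L$.
Proposition \ref{prop:gauss} and \eqref{eq:phiL} give $\bar z_t=\bar w$.
By \eqref{eq:L} and \eqref{eq:orth},
$$
\|z_t\|\le\|J(t_1)\|\le(1+o(1))\|w\| .
$$
Hence $z_t\to w$ as $t\uparrow t_1$, and $w\in\im L$.
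\end{proof}

The next statement has no exceptional set.

\begin{prop}\label{prop:flats}
Let $x\in X$ and $v,w\in T_x$, with $w$ horizontal at $v$.
Then $c(s)=\exp_x(v+sw)$, $s\in\R$, is a geodesic.
Moreover, for $y=c(0)$ there is a linear isometry $P:T_x\to T_y$ with
\begin{equation}\label{eq:P}
Pv=-\log_yx,\qquad Pw=\dot c(0).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:cont}, the conclusion passes to limits of triples $(x,v,w)$.
So we may assume that $\gamma_{xy}$ is regular for almost every $y$.
Identify $T_x$ with $V$. The case $w=0$ is Proposition \ref{prop:transport}, so let $w\ne0$.

Choose a norming functional $\xi$ of $w$ that vanishes on $\hh v$. The linear subspace
$$
S=\{z\in V:\xi(\hh z)=0\}
$$
contains $v$ and $w$, and $w$ is horizontal at each of its points.
Let $S_0$ be the set of generic $z\in S$ with $\hh z+S=V$.
Both conditions are Zariski open in $S$, and each holds somewhere on $S$.
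Indeed, $S$ meets every orbit, at a point where $\xi$ is maximal.
Also, if $\xi=\langle z,\cdot\rangle$, then $z\in S=(\hh z)^\perp$.
So $S\setminus S_0$ is a proper algebraic subset of $S$, and we may assume that $v\in S_0$.

Choose a subspace $\mathfrak m\subset\hh$ which is mapped isomorphically onto a complement
of $S$ by $B\mapsto Bv$. The map $(B,z)\mapsto e^Bz$ on $\mathfrak m\times S$ is a local
diffeomorphism at $(0,v)$. Thus a small neighborhood $\Omega$ of $v$ consists of generic vectors
and is smoothly foliated by the segments
$$
s\mapsto e^B(z+sw)=v'+sw' .
$$
Along each segment, the direction $w'=e^Bw$ is horizontal.
Let $\theta:\Omega\to\R^{n-1}$ be a Lipschitz smooth submersion whose fibers are these segments.

Apply the coarea formula to $\theta\circ\log_x$. Almost every fiber has finite length,
and at almost every point $y$ of such a fiber the following hold:
$\gamma_{xy}$ is regular, $L=D_y\log_x$ is linear, and $d\theta\circ L$ is onto $\R^{n-1}$.
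At such a point $L$ has rank at least $n-1$.
By Lemma \ref{lem:corank}, its image contains $w'$, which spans $\ker d\theta$.
Therefore $L$ has rank $n$. The same lemma now gives $L^{-1}w'=Pw'$, where $P$ is a
linear isometry sending $\log_xy$ to $-\log_yx$.

Such a fiber is a rectifiable arc, being the image of a segment under $\exp_x$.
Parametrize it by arclength as $\tau\mapsto\exp_x(v'+s(\tau)w')$, with $s$ increasing.
The function $s$ is Lipschitz. By the chain rule, the unit velocity of the arc equals
$s'(\tau)Pw'$ for almost every $\tau$. Hence $s'=1/\|w\|$ almost everywhere.
So $s\mapsto\exp_x(v'+sw')$ is $\|w\|$-Lipschitz, and it is a geodesic because $\log_x$ is $1$-Lipschitz.
The condition \eqref{eq:P} holds at almost all of its points.

Passing to limits, we see that $c$ is a geodesic of speed $\|w\|$ near $s=0$ and that \eqref{eq:P} holds.
The same argument applies at all points of the line $v+\R w$ that lie in $S_0$, that is, at all but finitely many.
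Thus $c$ is $\|w\|$-Lipschitz on $\R$, and hence it is a geodesic.
\end{proof}

Define $\rho(x,y)=|\log_xy|$ and $u=\frac12\rho^2$.
By Proposition \ref{prop:transport}, these functions are symmetric and
\begin{equation}\label{eq:affine}
\rho(\gamma(s),\gamma(t))=|t-s|\,|\dga(0)|
\end{equation}
for every geodesic $\gamma$. They are locally Lipschitz on $X\times X$.
We do not yet know that $\rho$ is a metric.

\begin{prop}\label{prop:first}
For every $x$ and almost every $y$, the differential of $u(x,\cdot)$ at $y$ is
$-\langle\log_yx,\cdot\,\rangle$.
\end{prop}

\begin{proof}
Consider $y\ne x$ with $L=D_y\log_x$ linear, and put $v=\log_xy$.
By Proposition \ref{prop:flats}, $\im L$ contains the span $N$ of the vectors horizontal at $v$.
Note that $N+\hh v=T_x$.

Let $\Sigma\subset T_x$ be an $H$-invariant submanifold of positive codimension.
At almost every point of $\log_x^{-1}(\Sigma)$ we have $\im L\subset T_v\Sigma$,
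and also $\hh v\subset T_v\Sigma$. This is impossible, so $\log_x^{-1}(\Sigma)$ is a null set.
By Section \ref{sub:H}, we may therefore assume that $v$ is generic.

Identify $T_x$ and $T_y$ with $V$ so that $-\log_yx=v$.
For each horizontal $w$, Proposition \ref{prop:flats} provides $g\in H$ with $gv=v$ and $L(gw)=w$.
Since $d\pi_v(gw)=d\pi_v(w)$ and $\|gw\|=\|w\|$, we have $gw=w$.
Thus $L$ is a contraction which is the identity on $N$.

Let $\nu\subset V^*$ be the annihilator of $\hh v$. It contains a norming functional $\xi_0$ of $v$.
Take a unit covector $\xi\in\nu$ close to $\xi_0$, and let $w$ be the unit vector normed by $\xi$.
Then $w$ is horizontal at $v$. By strict convexity it is close to $v/\|v\|$, so $N+\hh w=V$.
Both $\xi$ and $\xi\circ L$ are norming functionals of $w$, so both vanish on $\hh w$.
They also agree on $N$. Hence $\xi\circ L=\xi$.

By linearity this holds for all $\xi\in\nu$, in particular for $\xi=\langle v,\cdot\rangle$.
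The differential of $u(x,\cdot)$ is thus $\langle v,L\,\cdot\,\rangle=\langle v,\cdot\rangle$, as claimed.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}

Theorem \ref{thm:berwald} follows from Proposition \ref{prop:transport} by lifting the
geodesic to the universal cover. For Theorem \ref{thm:main} we keep $X$ simply connected at first.

Put $L=D_y\log_x$ and $L'=D_x\log_y$. We claim that for almost every $(x,y)$,
\begin{equation}\label{eq:adj}
\langle Lb,a\rangle=\langle b,L'a\rangle\qquad\text{for all }a\in T_x,\ b\in T_y .
\end{equation}
Take bi-Lipschitz charts for the two variables. Let $E_i(x)\in T_x$ and $E'_j(y)\in T_y$
be the coordinate vectors, which are defined almost everywhere and locally bounded.
By Proposition \ref{prop:first},
$$
\partial_{x_i}u=-\langle\log_xy,E_i(x)\rangle,\qquad
\partial_{y_j}u=-\langle\log_yx,E'_j(y)\rangle
$$
almost everywhere. The first expression is Lipschitz in $y$ and the second is Lipschitz in $x$,
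locally uniformly. So the mixed distributional derivative of $u$ equals both
$-\langle LE'_j,E_i\rangle$ and $-\langle L'E_i,E'_j\rangle$. This proves \eqref{eq:adj}.

By \eqref{eq:adj}, $L'L$ is self-adjoint and nonnegative for the inner product.
It is also a contraction for $\|\cdot\|$, so its eigenvalues are at most one. Therefore
\begin{equation}\label{eq:euc}
|Lb|\le|b|\qquad\text{for all }b\in T_y .
\end{equation}

Fix $x$ such that \eqref{eq:euc} holds for almost every $y$, and let $z\in X$ be arbitrary.
By \eqref{eq:chart}, $D_y\varphi_z=A_y+o(1)$ as $y\to z$, and $A_y$ preserves inner products.
Hence $\log_x\circ\,\varphi_z^{-1}$ is $(1+o(1))$-Lipschitz for the Euclidean norms on
balls shrinking to the origin. It follows that
$$
|\log_xy-\log_xz|\le(1+o(1))\,\rho(z,y),\qquad y\to z .
$$
Integrating along a geodesic and using \eqref{eq:affine}, we obtain
\begin{equation}\label{eq:hinge}
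|\log_xy-\log_xz|\le\rho(y,z)\qquad\text{for all }y,z\in X .
\end{equation}
By Lemma \ref{lem:cont}, this extends from almost every $x$ to every $x$.

Inequality \eqref{eq:hinge} implies the triangle inequality for $\rho$.
So $\rho$ is a metric with $d\le\rho\le\sqrt n\,d$, and by \eqref{eq:affine} every
$d$-geodesic $\gamma$ is a $\rho$-geodesic.
Apply \eqref{eq:hinge} at $x=\gamma(t)$, where $0\le t\le1$.
With $e=\dga(t)$ and $v=\log_xz$ we get
\begin{align*}
(1-t)\rho(z,\gamma(0))^2+t\rho(z,\gamma(1))^2&\ge(1-t)|v+te|^2+t|v-(1-t)e|^2\\
&=\rho(z,\gamma(t))^2+t(1-t)\rho(\gamma(0),\gamma(1))^2 .
\end{align*}
This is the CAT(0) inequality. It also shows that $\gamma$ is the only $\rho$-shortest path
between its endpoints. Thus $(X,\rho)$ is CAT(0) and has the same geodesics as $(X,d)$.

Isometries of $d$ induce linear isometries of the tangent spaces, so they preserve $\rho$.
For general $X$, the metric constructed on the universal cover therefore descends to $X$
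and has the stated properties. Theorem \ref{thm:main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:finsler}]
We work in the universal cover. By \eqref{eq:rep}, the tangent spaces of $\rho$ are $(T_x,|\cdot|)$,
and the same maps $A_y$ serve for both metrics.
Construct the charts of Lemma \ref{lem:chart} for $\rho$.
Euclidean norms are differentiable away from zero. So the proof of that lemma shows that
each function $\rho(q,\cdot)$ is strictly differentiable at every $z\ne q$ in the chart centered at $z$.
The charts are built from such functions. Hence their transition maps are strictly
differentiable everywhere, that is, they are $C^1$.

In one of these charts $\varphi$, put $F_z(b)=\|(D_z\varphi)^{-1}b\|$. By \eqref{eq:chart},
$$
d(y,y')=(1+o(1))\,F_z(\varphi(y')-\varphi(y)),\qquad y,y'\to z .
$$
So $F$ is continuous and induces $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
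Again we assume that $X$ is simply connected.
If $H$ is finite, then all vectors are horizontal, and $\exp_x$ is an isometry by
Proposition \ref{prop:flats}. This proves (1).

Suppose that $V$ is not Euclidean, and let $0\ne v\in T_x$.
The orbit of $v$ is not open in the sphere, so $\dim\hh v\le n-2$.
Thus there is a vector $w$, horizontal at $v$ and not proportional to it.
For every $t$, the curve $s\mapsto\exp_x(tv+sw)$ is a geodesic of $\rho$-speed $|w|$.
So \eqref{eq:hinge} is an equality for any two of its points.
By the flat triangle lemma \cite[II.2.9]{BH}, $\exp_x$ is $\rho$-isometric on each of the
half-planes $\{tv+sw:t\ge0\}$ and $\{tv+sw:t\le0\}$.
It is then $1$-Lipschitz on their union, and isometric there by \eqref{eq:hinge}.
Parallel lines in this flat plane stay at bounded $d$-distance, so they have equal $d$-speeds.
Hence $d$ restricts to a norm on the plane. This proves (2).

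A Gromov hyperbolic space contains no normed plane. In that case $V$ is Euclidean by (2),
and $d=\rho$. This proves (3).
\end{proof}

\section{Low dimensions}\label{sec:low}

In dimensions two and three the possibilities for $H$ can be listed, which gives a complete description.

\begin{cor}
A simply connected G-space of dimension $2$ or $3$ is Busemann NPC if and only if it is one of the following:
\begin{enumerate}
\item a strictly convex normed space;
\item a CAT(0) space;
\item a product $Y\times\R$ with distance $\psi(d_Y(y,y'),t-t')$, where $Y$ is a
two-dimensional CAT(0) G-space and $\psi$ is a strictly convex norm on $\R^2$ that is even in each variable.
\end{enumerate}
\end{cor}

\begin{proof}
The spaces in (1) and (2) are Busemann convex.
In (3), strict convexity implies that shortest paths are pairs of geodesics.
Busemann convexity then follows from the convexity and monotonicity of $\psi$.

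Conversely, let $X$ be Busemann NPC. The identity component of $H$ is trivial, or $SO(n)$,
or, for $n=3$, the group of rotations about an axis $\R e$.
The first case gives (1) by Corollary \ref{cor:rank}. The second gives (2), since then $d=\rho$.

In the third case, averaging over the rotations shows that $\|e\|\le\|e+z\|$ for all $z\perp e$.
So $e$ is horizontal at every $v$.
By the proof of Corollary \ref{cor:rank}, each line $s\mapsto\exp_x(v+se)$ is parallel to
$s\mapsto\exp_x(se)$. These lines cover $X$, and hence $(X,\rho)$ splits as $Y\times\R$ \cite[II.2.14]{BH}.
The factor $Y$ inherits unique extension of geodesics.
By \eqref{eq:P}, the factor $\R$ is tangent to the axis of rotation in every tangent space.
The norm of $V$ is invariant under the rotations and under $-1$.
So it depends only on the lengths of the components along and orthogonal to the axis.
As $d(x,y)=\|\log_xy\|$, the metric has the form (3).
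\end{proof}

\end{document}
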